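\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\RR}{\mathbb R}
\newcommand{\Ell}{\mathrm L}
\newcommand{\alg}{\mathcal C}
\newcommand{\uoLt}{\widehat\tau}
\newcommand{\sd}{\mathbin\triangle}
\DeclareMathOperator{\Orth}{Orth}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\midp}{mid}

\begin{document}

\title[Positive representations of topological groups]{Positive representations of arbitrary topological groups on vector lattices with a uo-Lebesgue topology}
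\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Hausdorff topological group has a topologically faithful, order indecomposable positive representation on a Dedekind complete vector lattice with a Hausdorff uo-Lebesgue topology. In fact, it is topologically isomorphic to an ergodic group of automorphisms of a Maharam algebra that preserve a Maharam submeasure. With measures in place of submeasures, only subgroups of unitary groups occur.

We also show that every strongly continuous isometric representation on a normed space is a subrepresentation of a positive representation of this kind. This is an analogue, for all normed spaces, of the Gaussian construction for Hilbert spaces. Both results rest on a general construction of invariant exhaustive submeasures. Finally, we prove an ordered version of von Neumann's bicommutant theorem for arbitrary groups of order automorphisms.
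\end{abstract}

\maketitle

\section{Introduction and overview}

\noindent Let $G$ be a topological group, and let $E$ be a Dedekind complete vector lattice. A \emph{positive representation} of $G$ on $E$ is a homomorphism from $G$ into the group of order automorphisms of $E$. It is \emph{order indecomposable} when $\{0\}$ and $E$ are its only invariant bands. These notions are the ordered counterparts of unitary and of irreducible representations; see \cite{dJW} for compact groups and \cite{dJR} for $\Ell_p$-spaces.

In \cite{DdJ}, Deng and de Jeu prepare the ground for a general theory of such representations. One of their main tools is the Hausdorff uo-Lebesgue topology, an abstract form of convergence in measure, together with the strong operator topology that it induces. They observe that the commutant of a representation in the orthomorphisms $\Orth(E)$ takes the place of a von Neumann algebra, and they announce ordered bicommutant theorems; see also \cite{DdJ2}.

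A first question about this theory is to which groups it applies. The Gelfand--Raikov theorem provides every locally compact group with enough irreducible unitary representations, but for other groups the unitary theory can be empty. Herer and Christensen \cite{HC} found the first groups without non-trivial unitary representations. Megrelishvili \cite{Meg} showed that the Polish group $H_+[0,1]$ of increasing homeomorphisms of the unit interval has no non-trivial strongly continuous isometric representation on any reflexive Banach space. Such groups have no non-trivial continuous actions on probability algebras, and one might expect the same obstruction for an abstract convergence in measure. Our main result, Theorem~\ref{thm:groups}, shows that there is no obstruction at all.

\smallskip
\emph{Every Hausdorff topological group has a topologically faithful, order indecomposable positive representation on a Dedekind complete vector lattice with a Hausdorff uo-Lebesgue topology.}
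\smallskip

The vector lattice is the space $\Ell_0(B)$ over a Maharam algebra $B$, and the group preserves a Maharam submeasure $\nu$ on $B$. In particular, there is a universal Polish group of the form $\Aut(B,\nu)$. Teleman \cite{Tel} showed that every topological group acts faithfully on some Banach lattice $C(K)$, but his construction supplies no order continuous topology. It is order continuity that makes the problem difficult.

We deduce the main result from a theorem on linear representations. The Gaussian construction realises an orthogonal representation on a Hilbert space inside the representation on $\Ell_0$ of a measure preserving action; see \cite[Appendix~E]{Kec}. Theorem~\ref{thm:linear} shows that Hilbert spaces lose their special position once submeasures are allowed.

\smallskip
\emph{Every strongly continuous representation by isometries of a normed space is topologically equivalent to a subrepresentation of a strongly continuous positive representation on a Dedekind complete vector lattice with a Hausdorff uo-Lebesgue topology.}
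\smallskip

The Maharam algebras in these results cannot, in general, be measure algebras. The existence of a Maharam algebra that is not a measure algebra is Talagrand's solution \cite{Tal} of problems of von Neumann and Maharam. It builds on work of Roberts \cite{Rob} and Farah \cite{Far}, and further examples are given in \cite{PV}. We use several ideas from these papers: Roberts's thin sets and selection lemma, Farah's large holes and his splitting of covers at their midpoints, and Talagrand's hierarchy of levels with weights that are insensitive to cutting. Those constructions proceed along a fixed increasing sequence of finite algebras, and the automorphisms that preserve such a sequence form a compact group. We replace the finite algebras by infinite sets that satisfy a chain condition, so that the submeasure can be defined without choices and inherits all symmetries of the data. Our construction is self-contained.

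The other basic theorem of unitary representation theory is the bicommutant theorem. An ordered bicommutant, in which the first commutant is taken in $\Orth(E)$, was studied by de Rijk \cite{dR}, who obtained a bicommutant theorem for atomic vector lattices. We do not know whether the results announced in \cite{DdJ} have appeared. In Theorem~\ref{thm:bicommutant} we identify the bicommutant of any group of order automorphisms as a strong closure, for every Dedekind complete vector lattice with a Hausdorff o-Lebesgue topology.

\smallskip
The sections are arranged as follows.

Section~\ref{sec:prelim} fixes the terminology. Section~\ref{sec:gates} introduces ladders in Boolean algebras and develops their combinatorics. In Section~\ref{sec:submeasure}, we associate an invariant exhaustive submeasure with every ladder, and give a criterion for ergodicity.

In Section~\ref{sec:linear}, we show that the weak$^*$ boxes in the dual of a normed space form a ladder, and obtain the theorem on isometric representations. Section~\ref{sec:groups} applies it to topological groups. Section~\ref{sec:bicommutant}, which contains the bicommutant theorem, can be read independently.

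\section{Preliminaries}\label{sec:prelim}

\noindent We work with real vector spaces and Archimedean vector lattices, and refer to \cite{AB} for their general theory. A locally solid linear topology is \emph{o-Lebesgue} when order convergence of nets implies topological convergence, and \emph{uo-Lebesgue} when unbounded order convergence does. A vector lattice $E$ has at most one Hausdorff uo-Lebesgue topology \cite{Con,Tay}; it is denoted by $\uoLt_E$. The \emph{strong operator topology} for a linear topology on $E$ is the topology of pointwise convergence. A representation is \emph{topologically faithful} when it is a homeomorphism onto its image in the strong operator topology. For positive representations, we use $\uoLt_E$ for this.

Let $\alg$ be a Boolean algebra. We write $a^{\mathrm c}$ for complements and $a\sd b$ for symmetric differences. A \emph{lower set} is a subset $H$ of $\alg$ such that $q\leq p\in H$ implies that $q\in H$. We say that $q$ \emph{decides} $a$ when $q\leq a$ or $q\wedge a=0$.

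A \emph{submeasure} on $\alg$ is an increasing subadditive map $\nu\colon\alg\to[0,\infty)$ with $\nu(0)=0$. It is \emph{exhaustive} when $\nu(a_i)\to0$ for every disjoint sequence $(a_i)$. A \emph{Maharam submeasure} on a complete Boolean algebra is a strictly positive submeasure such that $\nu(a_\alpha)\to0$ whenever $a_\alpha\downarrow0$. A complete Boolean algebra that carries one is a \emph{Maharam algebra}.

We shall use the following standard facts; see \cite[\S\S364 and 393]{Fre}. When $\nu$ is an exhaustive submeasure on $\alg$, the Hausdorff completion of $\alg$ in the pseudometric $\nu(a\sd b)$ is a complete Boolean algebra, and the continuous extension of $\nu$ to it is a Maharam submeasure. Automorphisms of $\alg$ that preserve $\nu$ extend to the completion.

Let $\nu$ be a Maharam submeasure on $B$, and let $K$ be the Stone space of $B$. We write $\Ell_0(B)$ for the universally complete vector lattice $C^\infty(K)$. Its Boolean algebra of bands is $B$. It is complete in the F-norm
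\[
\norm{u}_\nu\coloneqq\inf\{\,\varepsilon>0:\nu([\abs u>\varepsilon])\leq\varepsilon\,\},
\]
and the simple functions are dense. The resulting topology is locally solid. It is also uo-Lebesgue, because $v_\beta\downarrow0$ implies that $[v_\beta>\varepsilon]\downarrow0$ in $B$. Hence it equals $\uoLt_{\Ell_0(B)}$.

We let $\Aut(B,\nu)$ denote the group of $\nu$-preserving automorphisms of $B$, with the topology of pointwise convergence. Its elements induce isometric order automorphisms of $\Ell_0(B)$. By the density of the simple functions, this is a topologically faithful positive representation of $\Aut(B,\nu)$. Its restriction to a subgroup is order indecomposable precisely when the subgroup is \emph{ergodic}, that is, when it fixes no elements of $B$ other than $0$ and $1$.

Finally, an \emph{interval} $[m,n)$ is an interval of non-negative integers.

\section{Ladders, gates, and sieves}\label{sec:gates}

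\noindent In this section, we introduce the objects from which the submeasures will be built. The elements of the sets $P_n$ below should be thought of as pieces of information of complexity at most $n$.

\begin{definition}
A \emph{ladder} in a Boolean algebra $\alg$ is an increasing sequence $P_0\subseteq P_1\subseteq\dotsb$ of non-empty subsets of $\alg\setminus\{0\}$ such that:
\begin{enumerate}
\item[(L1)] for every $a\in\alg$, there exists a $c\geq1$ such that, for all $n$ and all $p\in P_n$, some $q\in P_{n+c}$ with $q\leq p$ decides $a$;
\item[(L2)] for every $n$, there exists an $R$ such that, among any $R$ elements of $P_n$, there are two with a common lower bound in $P_{n+1}$.
\end{enumerate}
\end{definition}

Condition (L2) is a graded form of the $\sigma$-bounded chain condition of Horn and Tarski \cite{HT}. It is important that $c$ may depend on $a$ in (L1). The elements $a$ for which such a $c$ exists form a subalgebra, so it suffices to verify (L1) for generators.

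We fix a ladder for this section and the next. For $k\geq1$, we set
\[
W_k\coloneqq2^{3^k},\qquad\alpha_k\coloneqq3^{-k},\qquad N_k\coloneqq(8W_k^2)^{3^k}.
\]
Thus $W_1=8$, $W_{k+1}=W_k^3$, and $W_k^{\alpha_k}=2$.

\begin{definition}\label{def:gates}
Gates and sieves are defined simultaneously, as follows.
\begin{enumerate}
\item A \emph{$k$-gate} is a pair $([m,n),H)$, where $m<n$ and $H$ is a lower set, with the following property. For every $p\in P_m$ and every family $F$ in $[m,n)$ with levels greater than $k$ and $w(F)\leq2W_k$, there exists a $q\in P_n\cap H$ with $q\leq p$ that passes $F$.
\item A \emph{sieve of level $k$} is a set $S$ of $L\geq2$ $k$-gates with pairwise disjoint intervals, labelled with $k$. Its \emph{weight} is
\[
w(S)\coloneqq\max\{\,W_k^{-1},\ 8W_k(L+1)^{-\alpha_k}\,\}.
\]
It is \emph{in} an interval $J$ when the intervals of its gates are contained in $J$. An element of $\alg$ \emph{passes} $S$ when it belongs to the lower set of at least one gate of $S$.
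\item A \emph{family} in $J$ is a finite set $F$ of sieves in $J$. Its weight $w(F)$ is the sum of their weights. An element \emph{passes} $F$ when it passes all sieves in $F$.
\end{enumerate}
\end{definition}

Since a sieve has at least two gates, the gates of a sieve in $[m,n)$ have intervals that are shorter than $[m,n)$. The definition is, therefore, a recursion on $n-m$. When $p$ passes a family, then so does every $q\leq p$. A sieve of level $k$ with $N_k$ gates has weight $W_k^{-1}$. An automorphism of $\alg$ that maps each $P_n$ onto itself takes gates to gates and sieves to sieves, and it preserves intervals, levels, and weights.

Our first lemma shows that most gates of a sieve can be discarded at little cost.

\begin{lemma}\label{lem:cut}
Let $S$ be a sieve of level $k$ in $[m,n)$ with $L$ gates, and suppose that $w(S)\leq W_k$. Then $L+1\geq W_k^3$. Each of the following operations produces sieves $S'\subseteq S$ with $w(S')\leq2w(S)$:
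\begin{enumerate}
\item \emph{cutting}: given a partition of $[m,n)$ into at most $W_k$ intervals, keep the gates in one suitably chosen interval;
\item \emph{trimming}: delete at most $W_k$ gates;
\item \emph{halving}: keep either the set $S^-$ of the first $\lfloor L/2\rfloor$ gates, or the set $S^+$ of the remaining ones.
\end{enumerate}
\end{lemma}

\begin{proof}
From $8W_k(L+1)^{-\alpha_k}\leq W_k$ we obtain $L+1\geq8^{3^k}=W_k^3$. Suppose that $S'\subseteq S$ has $L'$ gates, where $L'+1\geq(L+1)/W_k$. Then $L'\geq2$ and $w(S')\leq W_k^{\alpha_k}w(S)=2w(S)$. This covers parts (2) and (3). In part (1), each division point destroys at most one gate. If the $i$th interval contains $L_i$ gates, then $\sum_i(L_i+1)\geq L+1$, so that $L_i+1\geq(L+1)/W_k$ for some $i$.
\end{proof}

An element that passes $S'$ also passes $S$. The lemma applies to all members of a family with levels at least $k$ and weight at most $W_k$. We let $\midp(S)$ denote the right endpoint of the last interval of $S^-$. Thus $S^-$ is in $[m,\midp(S))$ and $S^+$ is in $[\midp(S),n)$.

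The next result will make our submeasures non-trivial. It corresponds to the main estimate in \cite{Tal}.

\begin{proposition}\label{prop:escape}
Let $m\leq n$, and let $F$ be a family in $[m,n)$ with levels at least $k$ and $w(F)\leq W_k$. For every $p\in P_m$, there exists a $q\in P_n$ with $q\leq p$ that passes $F$.
\end{proposition}

\begin{proof}
We use downward induction on $k$, for families with a given upper bound on their levels. When $k$ exceeds this bound, $F$ is empty and we can take $q=p$.

Let $S_1,\dotsc,S_r$ be the members of $F$ of level $k$. Then $r\leq W_k^2$, and each $S_i$ has at least $r$ gates by Lemma~\ref{lem:cut}. We select one gate from each $S_i$, with pairwise disjoint intervals, as in Roberts's selection lemma. Among all their gates, select one whose interval ends first. Remove its sieve, and remove the first gate of each other sieve. All remaining gates lie to the right of the selected one, and we can repeat the procedure.

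The selected intervals and the gaps around them partition $[m,n)$ into at most $2r+1\leq W_{k+1}$ intervals. Cut the members of $F$ of level greater than $k$ along this partition. For each interval $J$ of the partition, this gives a family $F_J$ in $J$ with levels greater than $k$ and $w(F_J)\leq2W_k$.

Starting from $p$, we traverse the partition from left to right. On $J=[a,b)$, we replace the current element of $P_a$ by an element of $P_b$ below it that passes $F_J$. When $J$ is a gap, the induction hypothesis allows this, since $2W_k\leq W_{k+1}$. When $J$ belongs to a selected gate, the definition of a gate allows this, and the new element can be taken in the lower set of that gate. The final element passes $F$.
\end{proof}

We also need a supply of light sieves.

\begin{lemma}\label{lem:short}
Let $H$ be a lower set, let $m\geq0$, and let $1\leq c\leq W_k$. Suppose that, for $m\leq j<m+cN_k$, there is an element of $P_{j+c}\cap H$ below each element of $P_j$. Then there exists a sieve in $[m,m+cN_k)$ of weight $W_k^{-1}$ that is passed only by elements of $H$.
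\end{lemma}

\begin{proof}
A sieve of level greater than $k$ and weight at most $2W_k$ has more than $c$ gates, so it does not fit in an interval of length $c$. Hence $([j,j+c),H)$ is a $k$-gate for each $j$ as in the statement. Take $N_k$ consecutive such gates.
\end{proof}

Together with (L1), this yields the following.

\begin{corollary}\label{cor:decide}
Let $a\in\alg$, $m\geq0$, and $\varepsilon>0$. For all sufficiently large $n$, there exists a sieve in $[m,n)$ of weight less than $\varepsilon$ that is passed only by elements that decide $a$.
\end{corollary}

\section{The submeasure of a ladder}\label{sec:submeasure}

\noindent We say that a family $F$ in $[0,n)$ \emph{blocks $a$ at $n$} when no $q\in P_n$ with $q\leq a$ passes $F$. For $a\in\alg$, we set
\begin{align*}
\nu_n(a)&\coloneqq\inf\bigl(\{1\}\cup\{\,w(F):F\text{ blocks }a\text{ at }n\,\}\bigr),\\
\nu(a)&\coloneqq\limsup_{n\to\infty}\nu_n(a).
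\end{align*}
In this section, we show that $\nu$ is an exhaustive submeasure. We start with its more elementary properties.

\begin{proposition}\label{prop:basic}
The map $\nu$ is a submeasure on $\alg$. It is invariant under every automorphism of $\alg$ that maps each $P_n$ onto itself. Furthermore:
\begin{enumerate}
\item $\nu(p)\geq W_k^{-1}$ when $p\in P_m$ and $m\leq W_k$;
\item $\nu(a)\leq W_k^{-1}$ when, for all $j<N_k$ and $p\in P_j$, there exists a $q\in P_{j+1}$ with $q\leq p$ and $q\wedge a=0$;
\item $\nu_n(a)\leq2\nu_{n'}(a)$ for $n\leq n'$. Consequently, $\nu_n(a)\leq2\nu(a)$ for all $n$, and $\liminf_n\nu_n(a)\geq\nu(a)/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
It is clear that $\nu$ is increasing and invariant, and that $\nu(0)=0$. Suppose that $F_1$ and $F_2$ block $a_1$ and $a_2$ at $n$, respectively, and that $S$ is a sieve in $[0,n)$ that is passed only by elements that decide $a_1$. Then $F_1\cup F_2\cup\{S\}$ blocks $a_1\vee a_2$ at $n$. Hence Corollary~\ref{cor:decide} shows that $\nu$ is subadditive.

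For part (1), take $n\geq m$ and a family $F$ in $[0,n)$ with $w(F)<W_k^{-1}$. All its levels are greater than $k$. Each of its sieves has at most $m$ gates that start before $m$. Trimming these gives a family in $[m,n)$ of weight at most $2w(F)\leq W_1$. By Proposition~\ref{prop:escape}, $F$ does not block $p$ at $n$.

Part (2) follows from Lemma~\ref{lem:short} with $c=1$ and $m=0$.

For part (3), suppose that $F$ blocks $a$ at $n'$ and that $w(F)<1$. Cutting at $n$ gives families $F_1$ in $[0,n)$ and $F_2$ in $[n,n')$, of total weight at most $2w(F)$. If some $q\in P_n$ with $q\leq a$ passed $F_1$, then Proposition~\ref{prop:escape} would give an element of $P_{n'}$ below $q$ that passes $F$. Hence $F_1$ blocks $a$ at $n$.
\end{proof}

The following lemma is the heart of the construction. A gate must serve all elements of the infinite set $P_m$ at once, and (L2) is what allows us to achieve this with boundedly many families.

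\begin{lemma}\label{lem:onegate}
Let $(a_i)_{i=1}^\infty$ be a disjoint sequence in $\alg$, and let $k\geq1$, $m\geq0$, and $\delta>0$. There exists a $b>m$ with the following property. For all $i>b$ and $n>b$, there are a $k$-gate $([m,b),H)$ and a family $F'$ in $[0,n)$ with $w(F')<\delta$, such that no $q\in P_n\cap H$ with $q\leq a_i$ passes $F'$.
\end{lemma}

\begin{proof}
Set $V\coloneqq2W_k$, and note that $10V\leq W_{k+1}$. Set $u_j\coloneqq a_1\vee\dotsb\vee a_j$. For $j>m$, we say that $p\in P_m$ is \emph{obstructed at $j$} when there exists a family in $[m,j)$, with levels greater than $k$ and weight at most $2V$, that is passed by no $q\in P_j$ with $q\leq p\wedge u_j$. Let $O_j$ be the set of those $p\in P_m$ that are obstructed at some $j'\geq j$. The sets $O_j$ decrease.

Call a subset of $P_m$ \emph{scattered} when no two distinct members have a common lower bound in $P_{m+1}$. By (L2), the largest cardinality of a scattered subset of $O_j$ is finite. It decreases with $j$, so it has a constant value $r$ for all $j$ from some $j_0>m$ onwards. For $j\geq j_0$, choose a scattered set $Q_j\subseteq O_j$ with $r$ elements. Then $Q_j$ is a maximal scattered subset of $O_{j_0}$ as well. Hence:
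\begin{equation}\label{eq:predense}
\parbox{0.8\textwidth}{every element of $O_{j_0}$ has a common lower bound in $P_{m+1}$ with some element of $Q_j$.}
\end{equation}
For each $p\in Q_j$, choose an integer $j_p\geq j$ at which $p$ is obstructed, and a family $F_{j,p}$ that witnesses this.

For an integer $z$, set
\[
\lambda_j(z)\coloneqq\sum_{p\in Q_j}\ \sum_{S\in F_{j,p},\ \midp(S)=z}w(S).
\]
Then $\sum_z\lambda_j(z)\leq2Vr$. Along a subsequence of the $j$'s, the functions $\lambda_j$ converge pointwise to a summable function $\lambda$. Choose $b>j_0$ such that $\sum_{z>b}\lambda(z)<\delta/2$.

Now take $i>b$ and $n>b$. Fix a $j\geq\max\{i,n\}$ in the subsequence such that $\sum_{b<z\leq n}\lambda_j(z)<\delta/2$. Set
\begin{align*}
F_p^-&\coloneqq\{\,S^-:S\in F_{j,p},\ \midp(S)\leq b\,\}\qquad(p\in Q_j),\\
F'&\coloneqq\{\,S^-:p\in Q_j,\ S\in F_{j,p},\ b<\midp(S)\leq n\,\},\\
H&\coloneqq\{\,q:q\leq u_{j_0}\,\}\cup\bigcup_{p\in Q_j}\{\,q:q\leq p\text{ and }q\text{ passes }F_p^-\,\}.
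\end{align*}
Each $F_p^-$ is a family in $[m,b)$ of weight at most $4V$, and $F'$ is a family in $[m,n)$ of weight less than $\delta$.

We show that $([m,b),H)$ is a $k$-gate. Take $p'\in P_m$ and a family $F$ in $[m,b)$ with levels greater than $k$ and $w(F)\leq V$. We need an element of $P_b\cap H$ below $p'$ that passes $F$.

Suppose first that $p'\notin O_{j_0}$. Cut $F$ at $j_0$; both parts have weight at most $2V$. Since $p'$ is not obstructed at $j_0$, some $q\in P_{j_0}$ with $q\leq p'\wedge u_{j_0}$ passes the first part. By Proposition~\ref{prop:escape}, some element of $P_b$ below $q$ passes the second part. This element is as required.

Suppose next that $p'\in O_{j_0}$. By \eqref{eq:predense}, there exist $p\in Q_j$ and $q\in P_{m+1}$ with $q\leq p\wedge p'$. Trimming the first gate from each sieve in $F\cup F_p^-$ gives a family in $[m+1,b)$ with levels greater than $k$ and weight at most $10V\leq W_{k+1}$. By Proposition~\ref{prop:escape}, some element of $P_b$ below $q$ passes it. Again, this element is as required.

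Finally, suppose that some $q\in P_n\cap H$ with $q\leq a_i$ passes $F'$. Since $i>j_0$, the non-zero element $q$ is disjoint from $u_{j_0}$. Hence there is a $p\in Q_j$ such that $q\leq p$ and $q$ passes $F_p^-$. It follows that $q$ passes all $S\in F_{j,p}$ with $\midp(S)\leq n$. The halves $S^+$ of the other members of $F_{j,p}$ form a family in $[n,j_p)$ with levels greater than $k$ and weight at most $4V$. Proposition~\ref{prop:escape} now gives a $q'\in P_{j_p}$ with $q'\leq q$ that passes $F_{j,p}$. Since $q'\leq p\wedge a_i\leq p\wedge u_{j_p}$, this contradicts the choice of $F_{j,p}$.
\end{proof}

\begin{theorem}\label{thm:exhaustive}
The submeasure $\nu$ of a ladder is exhaustive.
\end{theorem}

\begin{proof}
Take a disjoint sequence $(a_i)$ and a $k\geq1$. Set $N\coloneqq N_k$ and $\delta\coloneqq(NW_k)^{-1}$. Apply Lemma~\ref{lem:onegate} $N$ times, starting with $m=0$ and using each $b$ as the next $m$. This gives $0=b_0<b_1<\dotsb<b_N$.

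Take $i>b_N$ and $n>b_N$, and let $([b_{s-1},b_s),H_s)$ and $F'_s$ be the corresponding gates and families for $s=1,\dotsc,N$. These gates form a sieve $S$ of weight $W_k^{-1}$. An element $q\in P_n$ with $q\leq a_i$ that passes $S$ belongs to some $H_s$, and then it does not pass $F'_s$. Hence $\{S\}\cup F'_1\cup\dotsb\cup F'_N$ blocks $a_i$ at $n$. We conclude that $\nu(a_i)\leq2W_k^{-1}$ for all $i>b_N$.
\end{proof}

We let $B$ denote the completion of $\alg$ with respect to $\nu$. It is a non-trivial Maharam algebra, and we keep the same notation for the elements of $\alg$ and their images in $B$. The last result of this section will give us order indecomposability.

\begin{proposition}\label{prop:ergodic}
Let $\Gamma$ be a group of automorphisms of $\alg$ that map each $P_n$ onto itself. Suppose that, for all sufficiently large $n$ and all $p,p'\in P_n$, there exists a $g\in\Gamma$ such that $p$ and $gp'$ have a common lower bound in $P_{n+1}$. Then $\Gamma$ acts ergodically on $B$.
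\end{proposition}

\begin{proof}
Suppose that $\Gamma$ fixes an $e\in B\setminus\{0,1\}$. Set $\delta\coloneqq\min\{\nu(e),\nu(e^{\mathrm c})\}/10$, and choose $a\in\alg$ with $\nu(a\sd e)<\delta$. By part (3) of Proposition~\ref{prop:basic}, we can fix an $n$ for which the hypothesis holds, and such that $\nu_n(a)>4\delta$ and $\nu_n(a^{\mathrm c})>4\delta$.

Choose $k$ with $n+1\leq W_k$, and $a'\in\alg$ with $\nu(a'\sd e)<\min\{\delta,(4W_k)^{-1}\}$. Then $\nu(a\sd a')<2\delta$. Since $e$ is fixed, the same part of Proposition~\ref{prop:basic} shows that
\begin{equation}\label{eq:almostfixed}
\nu_{n'}(a'\sd ga')<W_k^{-1}\quad\text{for all }n'\text{ and all }g\in\Gamma.
\end{equation}
Fix $n'>n+1$ so large that a family $F$ with $w(F)<2\delta$ blocks $a\sd a'$ at $n'$, and that there exists a sieve $D$ in $[n+1,n')$ with $w(D)<1$ that is passed only by elements that decide $a'$.

Cutting $F$ at $n$ gives families $F_1$ in $[0,n)$ and $F_2$ in $[n,n')$, each of weight less than $4\delta$. By the choice of $n$, there exist $p,p'\in P_n$ that pass $F_1$, with $p\leq a$ and $p'\leq a^{\mathrm c}$. Take $g\in\Gamma$ and $q_0\in P_{n+1}$ with $q_0\leq p\wedge gp'$. By \eqref{eq:almostfixed}, some family $F_3$ with $w(F_3)<W_k^{-1}$ blocks $a'\sd ga'$ at $n'$; its levels are greater than $k$.

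Trim all gates that start before $n+1$ from the sieves in $F_2\cup gF_2\cup F_3$, and add $D$ and $gD$. The result is a family in $[n+1,n')$ of weight less than $16\delta+2W_k^{-1}+2<W_1$. By Proposition~\ref{prop:escape}, some $q\in P_{n'}$ with $q\leq q_0$ passes it.

Both $q$ and $g^{-1}q$ now pass $F$ and decide $a'$. Neither of them is below $a\sd a'$. Since $q\leq a$ and $g^{-1}q\leq a^{\mathrm c}$, this forces $q\leq a'$ and $g^{-1}q\wedge a'=0$. Hence $q\leq a'\sd ga'$. This is impossible, because $q$ passes $F_3$.
\end{proof}

\section{Isometric representations inside positive representations}\label{sec:linear}

\noindent Let $X\neq\{0\}$ be a normed space. We write $\Iso(X)$ for its group of surjective linear isometries, with the strong operator topology. In this section, we construct a ladder that is invariant under $\Iso(X)$.

For $x\in X$, define $\hat x\colon X^*\to\RR$ by $\hat x(f)\coloneqq f(x)$. Let $\alg$ be the algebra of subsets of $X^*$ that is generated by the half-spaces $\{\hat x>s\}$, where $\norm x=1$ and $s\in\RR$. The group $\Iso(X)$ acts on $X^*$ by $gf\coloneqq f\circ g^{-1}$. It then acts on $\alg$, and $g\{\hat x>s\}=\{\widehat{gx}>s\}$.

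For $h\in X^*$, a non-empty finite set $A$ of unit vectors in $X$, and $r>0$, we consider the \emph{box}
\[
U(h,A,r)\coloneqq\{\,f\in X^*:\abs{f(x)-h(x)}\leq r\text{ for all }x\in A\,\}\in\alg.
\]
Set $t_0\coloneqq4$ and $t_{n+1}\coloneqq12t_n^3$. We let $P_n$ be the set of all boxes $U(h,A,r)$ such that $\norm h\leq t_n$, $A$ has at most $t_n$ elements, and $r\geq1/t_n$. Each $P_n$ is invariant under $\Iso(X)$. In the following proofs we may shrink a box in $P_n$, and thus suppose that $r=1/t_n$.

\begin{lemma}\label{lem:halfspaces}
Let $p\in P_n$, let $x$ and $y$ be unit vectors, and let $s,s'\in\RR$. Suppose that $\norm{x-y}+\abs{s-s'}\leq1/(8t_n^2)$. Then there exists a $q\in P_{n+1}$ with $q\subseteq p$ that is either contained in both $\{\hat x>s\}$ and $\{\hat y>s'\}$, or disjoint from both.
\end{lemma}

\begin{proof}
Write $t=t_n$ and $p=U(h,A,1/t)$. Take $\varphi\in X^*$ with $\norm\varphi=\varphi(x)=1$. For a suitable choice of sign, $h'\coloneqq h\pm\varphi/(2t)$ satisfies $\abs{h'(x)-s}\geq1/(2t)$. Since $\norm{h'}\leq2t$, the numbers $h'(x)-s$ and $h'(y)-s'$ differ by at most $1/(4t)$. We can take $q\coloneqq U(h',A\cup\{x,y\},1/(8t))$.
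\end{proof}

\begin{proposition}
The sequence $(P_n)$ is a ladder in $\alg$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:halfspaces}, with $y=x$ and $s'=s$, gives (L1) for the generators.

We turn to (L2). Write $t=t_n$. Suppose that $p_i=U(h_i,A_i,1/t)\in P_n$ for $i=1,\dotsc,R$, and that no two of these boxes have a common lower bound in $P_{n+1}$. Let $T_i\colon\ell_1^t\to X$ be a linear contraction that maps the standard basis onto $A_i$. Set $v_i\coloneqq h_i\circ T_i\in\ell_\infty^t$, so that $\norm{v_i}_\infty\leq t$.

Take $i<j$. The set
\[
\{\,(h\circ T_i,h\circ T_j):h\in X^*,\ \norm h\leq12t^3\,\}\subseteq\ell_\infty^{2t}
\]
is compact and convex. Its distance to $(v_i,v_j)$ is greater than $1/(2t)$, since otherwise some box $U(h,A_i\cup A_j,1/(2t))\in P_{n+1}$ would be contained in $p_i\cap p_j$. By the separation theorem, there exist $\lambda_{ij},\mu_{ij}\in\ell_1^t$ with $\norm{\lambda_{ij}}_1+\norm{\mu_{ij}}_1=1$ and
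\[
v_i(\lambda_{ij})+v_j(\mu_{ij})>12t^3\norm{T_i\lambda_{ij}+T_j\mu_{ij}}+\frac1{2t}.
\]
The left-hand side is at most $t$. Hence
\begin{equation}\label{eq:separation}
\norm{T_i\lambda_{ij}+T_j\mu_{ij}}<\frac1{12t^2}\quad\text{and}\quad v_i(\lambda_{ij})+v_j(\mu_{ij})>\frac1{2t}.
\end{equation}

Set $\eta\coloneqq1/(16t^2)$. The triples $(v_i,\lambda_{ij},\mu_{ij})$ lie in a bounded subset of $\ell_\infty^t\oplus_1\ell_1^t\oplus_1\ell_1^t$ that depends only on $t$. Partition this subset into finitely many cells of diameter at most $\eta$, and colour the pair $i<j$ by the cell of its triple. Suppose that $R$ is large enough, in terms of $t$, for Ramsey's theorem to give three indices whose pairs all have the same colour. We denote them by $1<2<3$, and set $\lambda\coloneqq\lambda_{12}$ and $\mu\coloneqq\mu_{12}$.

Then $\norm{v_1-v_2}_\infty\leq\eta$, and $\norm{T_i\lambda+T_j\mu}<1/(12t^2)+\eta$ for $1\leq i<j\leq3$. Since
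\[
T_2\lambda+T_2\mu=(T_2\lambda+T_3\mu)-(T_1\lambda+T_3\mu)+(T_1\lambda+T_2\mu),
\]
it follows from \eqref{eq:separation} that
\[
\frac1{2t}-\eta<v_2(\lambda)+v_2(\mu)=h_2(T_2\lambda+T_2\mu)<\frac1{4t}+3t\eta.
\]
This contradicts the choice of $\eta$. Hence $R$ is bounded in terms of $t$.
\end{proof}

We can now prove our result on isometric representations.

\begin{theorem}\label{thm:linear}
Let $X\neq\{0\}$ be a normed space. There exist a complete Boolean algebra $B$ with a Maharam submeasure $\nu$, a homomorphism $\pi\colon\Iso(X)\to\Aut(B,\nu)$, and a linear map $J\colon X\to\Ell_0(B)$ such that:
\begin{enumerate}
\item $J$ is a homeomorphism onto its range, for the norm topology on $X$ and the Hausdorff uo-Lebesgue topology on $\Ell_0(B)$;
\item $\pi(g)Jx=Jgx$ for all $g\in\Iso(X)$ and $x\in X$;
\item $\pi$ is a homeomorphism onto its range;
\item $B$ and $\Ell_0(B)$ are separable when $X$ is separable.
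\end{enumerate}
Let $\Gamma$ be a subgroup of $\Iso(X)$, and let $C\geq1$. Suppose that, for every finite dimensional subspace $Y$ of $X$, there exists a $g\in\Gamma$ such that
\begin{equation}\label{eq:mixing}
\norm y\leq C\norm{y+gy'}\quad\text{for all }y,y'\in Y.
\end{equation}
Then $\pi(\Gamma)$ is ergodic.
\end{theorem}

\begin{proof}
Let $\nu$ be the submeasure of the ladder of boxes, and let $B$ be the completion of $\alg$. By Theorem~\ref{thm:exhaustive}, $\nu$ is a Maharam submeasure on $B$. The action of $\Iso(X)$ on $\alg$ preserves $\nu$, and we let $\pi$ be its extension to $B$.

We need three estimates. The first is that
\begin{equation}\label{eq:upper}
\nu(\{\abs{\hat x}>1\})\leq W_k^{-1}\quad\text{when }\norm x\leq1/(2t_{N_k}).
\end{equation}
Indeed, suppose that $x\neq0$, and take $j<N_k$ and $U(h,A,1/t_j)\in P_j$. Adding $x/\norm x$ to $A$ gives a smaller box in $P_{j+1}$, on which $\abs{\hat x}\leq\norm x(t_j+1)\leq1$. Thus part (2) of Proposition~\ref{prop:basic} applies. The same part, combined with Lemma~\ref{lem:halfspaces}, shows for unit vectors $x$ and $y$ that
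\begin{equation}\label{eq:continuity}
\nu(\{\hat x>s\}\sd\{\hat y>s'\})\leq W_k^{-1}\quad\text{when }\norm{x-y}+\abs{s-s'}\leq1/(8t_{N_k}^2).
\end{equation}
Finally, when $\norm\varphi=\varphi(x)=\norm x=1$, the box $U(\varphi,\{x\},1/4)\in P_0$ is contained in $\{\hat x>1/2\}$. Part (1) of Proposition~\ref{prop:basic} now implies that
\begin{equation}\label{eq:lower}
\nu(\{\abs{\hat x}>1/2\})\geq1/8\quad\text{when }\norm x\geq1.
\end{equation}

We define $J$. For an arbitrary function $u\colon X^*\to\RR$, let $\norm u_\nu$ be the infimum of all $\varepsilon>0$ such that $\{\abs u>\varepsilon\}$ is contained in some $a\in\alg$ with $\nu(a)\leq\varepsilon$. This is a subadditive functional. The closure $\mathcal L$ of the $\alg$-simple functions with respect to it is a vector space. Since $\Ell_0(B)$ is complete, the natural map from the $\alg$-simple functions into $\Ell_0(B)$ extends to a linear map on $\mathcal L$. This extension preserves $\norm{\,\cdot\,}_\nu$ and intertwines the actions of $\Iso(X)$.

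Take $x\in X$. By \eqref{eq:upper}, $\nu(\{\abs{\hat x}>n\})\to0$. On $\{\abs{\hat x}\leq n\}$, the function $\hat x$ is a uniform limit of $\alg$-simple functions. Hence $\hat x\in\mathcal L$, and we let $Jx$ be its image in $\Ell_0(B)$. Then $J$ is linear and part (2) holds. Applying \eqref{eq:upper} to $x/\varepsilon$ shows that $J$ is continuous. By \eqref{eq:lower}, $\norm{Jx}_\nu\geq1/8$ whenever $\norm x\geq1$. It follows by scaling that $J$ is injective and has a continuous inverse on its range. This proves part (1).

By \eqref{eq:continuity}, the map $g\mapsto\pi(g)a$ is continuous when $a$ is a half-space. The Boolean operations are continuous, $\alg$ is dense in $B$, and the $\pi(g)$ are isometries. Hence this map is continuous for all $a\in B$, so that $\pi$ is continuous. Parts (1) and (2) show that $\pi$ is injective and that its inverse is continuous. This proves part (3). Part (4) also follows from \eqref{eq:continuity}.

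For the final statement, take $p=U(h,A,1/t_n)$ and $p'=U(h',A',1/t_n)$ in $P_n$. Let $Y$ be the span of $A\cup A'$, and choose $g\in\Gamma$ as in \eqref{eq:mixing}. Then also $\norm{y'}\leq(C+1)\norm{y+gy'}$. Hence $y+gy'\mapsto h(y)+h'(y')$ is a well-defined functional on $Y+gY$ of norm at most $(2C+1)t_n$. Let $h''$ be a Hahn--Banach extension of it. The box $U(h'',A\cup gA',1/t_n)$ is contained in $p\cap gp'$, and it belongs to $P_{n+1}$ as soon as $2C+1\leq12t_n^2$. Thus Proposition~\ref{prop:ergodic} applies.
\end{proof}

When $\rho$ is a strongly continuous isometric representation of a group on $X$, then $\pi\circ\rho$ is a strongly continuous positive representation on $\Ell_0(B)$, and $J$ identifies $\rho$ with a subrepresentation of it. This is the second statement in the introduction.

\section{Order indecomposable representations of topological groups}\label{sec:groups}

\noindent To apply Theorem~\ref{thm:linear} to a given group, we need a faithful isometric representation that satisfies \eqref{eq:mixing}. For this we use a known characterisation of precompactness, due to Solecki \cite{Sol} and Uspenskij \cite{Usp2}. We include the short proof.

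\begin{lemma}\label{lem:precompact}
Let $G$ be a topological group that is not precompact. There exists a neighbourhood $V$ of the identity such that $AVA^{-1}\neq G$ for every finite $A\subseteq G$.
\end{lemma}

\begin{proof}
Take a neighbourhood $U$ of the identity such that $FU\neq G$ for all finite $F$, and choose $V$ with $VV^{-1}\subseteq U$. Suppose that $AVA^{-1}=G$ for a finite $A$. Then we can write $G=\bigcup_{i\in I}F_iC_i$, where $I$ and the $F_i$ are finite and the $C_i$ are right translates of $V$. Choose such an expression with $I$ minimal, and take $j\in I$ and $g\notin F_jU$. Since $C_jC_j^{-1}\subseteq U$, the sets $gC_j$ and $F_jC_j$ are disjoint. Hence $C_j\subseteq\bigcup_{i\neq j}g^{-1}F_iC_i$, and $j$ can be removed from $I$ after enlarging the other $F_i$. This is a contradiction.
\end{proof}

The following is our main result.

\begin{theorem}\label{thm:groups}
Let $G$ be a Hausdorff topological group. There exists a complete Boolean algebra $B$ with a Maharam submeasure $\nu$ such that $G$ is topologically isomorphic to an ergodic subgroup of $\Aut(B,\nu)$.

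Consequently, $G$ has a topologically faithful, order indecomposable positive representation on the Dedekind complete vector lattice $\Ell_0(B)$. The Hausdorff uo-Lebesgue topology of $\Ell_0(B)$ is given by a complete $G$-invariant F-norm. When $G$ is second countable, $B$ and $\Ell_0(B)$ can be taken to be separable.
\end{theorem}

\begin{proof}
Suppose first that $G$ is precompact. Then it is a dense subgroup of a compact group $K$, which is metrisable when $G$ is second countable. Let $(B,\nu)$ be the measure algebra of the Haar measure on $K$. Left translation is a continuous injective homomorphism from $K$ into $\Aut(B,\nu)$, hence a topological embedding. An element of $B$ that is fixed by $G$ is fixed by $K$, so it is $0$ or $1$.

Suppose now that $G$ is not precompact, and take $V$ as in Lemma~\ref{lem:precompact}. Choose a continuous left invariant pseudometric $d_0\leq1$ on $G$ whose open unit ball around the identity is contained in $V$. Choose a set $\mathcal D$ of continuous left invariant pseudometrics that generates the topology of $G$, such that $d_0\leq d\leq1$ for all $d\in\mathcal D$. When $G$ is second countable, we take a single metric for $\mathcal D$.

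We use the construction of Arens and Eells \cite{AE}. Call $\varphi\colon G\times\mathcal D\to[0,1]$ \emph{admissible} when $\abs{\varphi(g,d)-\varphi(g',d)}\leq d(g,g')$ for all $g,g'\in G$ and $d\in\mathcal D$. For a finitely supported $x\colon G\times\mathcal D\to\RR$, set
\[
\norm x\coloneqq\sup\Bigl\{\,\Bigl\lvert\sum_{(g,d)}x(g,d)\varphi(g,d)\Bigr\rvert:\varphi\text{ is admissible}\,\Bigr\}.
\]
Let $X$ be the normed space that is obtained by factoring out the kernel of this seminorm. It is separable when $G$ is second countable. Left translation gives an isometric representation $\rho$ of $G$ on $X$. Since the point masses satisfy $\norm{\delta_{(g,d)}-\delta_{(g',d)}}=d(g,g')$, this representation is topologically faithful.

Let $Y$ be a finite dimensional subspace of $X$. There is a finite $A\subseteq G$ such that the elements of $Y$ have representatives that are supported in $A\times\mathcal D$. Take $g\notin AVA^{-1}$. Then $d(a,ga')=1$ for all $a,a'\in A$ and $d\in\mathcal D$. When $\varphi$ is admissible, then so is
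\[
(g',d)\mapsto\min\{\,\varphi(g',d),\ d(g',gA)\,\}.
\]
This function agrees with $\varphi$ on $A\times\mathcal D$ and vanishes on $gA\times\mathcal D$. Hence $\norm y\leq\norm{y+\rho(g)y'}$ for all $y,y'\in Y$. Theorem~\ref{thm:linear} now shows that $\pi\circ\rho$ is a topological isomorphism from $G$ onto an ergodic subgroup of $\Aut(B,\nu)$.

The remaining statements follow from the facts in Section~\ref{sec:prelim}.
\end{proof}

\begin{corollary}
There exists a separable Maharam algebra $B$ with a Maharam submeasure $\nu$ such that every Polish group is topologically isomorphic to a closed subgroup of the Polish group $\Aut(B,\nu)$.
\end{corollary}

\begin{proof}
By \cite{Usp1}, the homeomorphism group of the Hilbert cube contains a copy of every Polish group. Apply Theorem~\ref{thm:groups} to this group. The group $\Aut(B,\nu)$ is Polish, being closed in the isometry group of the Polish space $B$, and Polish subgroups of Polish groups are closed.
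\end{proof}

\begin{remark}
The representation in Theorem~\ref{thm:groups} restricts to the ideal that is generated by the constant function $1$. This ideal is a Dedekind complete Banach lattice $C(K)$, on which $G$ acts by isometries. The restricted representation is again order indecomposable, and it is topologically faithful with respect to $\uoLt_{C(K)}$.
\end{remark}

\begin{remark}
Measure algebras do not suffice in Theorem~\ref{thm:groups}. Suppose that $B$ carries a strictly positive $\sigma$-additive probability measure $\mu$. Then $\mu$ and $\nu$ are mutually absolutely continuous in the $\varepsilon$--$\delta$ sense. Since $\nu$ is invariant, this holds uniformly for all measures in the closed convex hull of the orbit of $\mu$ under $\Aut(B,\nu)$. This hull is, therefore, weakly compact, and the Ryll-Nardzewski theorem gives an invariant measure $\mu'$ in it. Hence $\Aut(B,\nu)$ embeds topologically into the unitary group of $\Ell_2(\mu')$.

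By \cite{Meg}, the algebra that we obtain for $G=H_+[0,1]$ is thus not a measure algebra. In particular, the above contains a proof of Talagrand's theorem that such Maharam algebras exist.
\end{remark}

\section{An ordered bicommutant theorem}\label{sec:bicommutant}

\noindent Let $E$ be a Dedekind complete vector lattice, and let $G$ be a group of order automorphisms of $E$. We let $\mathcal Z_G$ denote the commutant of $G$ in $\Orth(E)$, and $\mathcal A_G$ the algebra that is generated by $G$ and $\Orth(E)$. Since $\Orth(E)$ is commutative, $\mathcal A_G$ is contained in the commutant of $\mathcal Z_G$. We shall show that it is strongly dense there.

The proof follows von Neumann's argument with $n$-tuples, but the orthogonal projection onto a cyclic subspace is now taken pointwise. The theorem applies, in particular, to $\uoLt_E$ and to the norm topology of a Banach lattice with an order continuous norm.

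\begin{theorem}\label{thm:bicommutant}
Let $E$ be a Dedekind complete vector lattice with a Hausdorff o-Lebesgue topology $\tau$, and let $G$ be a group of order automorphisms of $E$. For a linear map $T\colon E\to E$, the following are equivalent:
\begin{enumerate}
\item $T$ commutes with $\mathcal Z_G$;
\item for all $x_1,\dotsc,x_n\in E$, there exist order projections $e_\alpha\uparrow I$ and operators $S_\alpha\in\mathcal A_G$ such that $S_\alpha x_i=e_\alpha Tx_i$ for all $\alpha$ and $i$;
\item $T$ is in the closure of $\mathcal A_G$ in the strong operator topology for $\tau$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (2) implies part (3), because $e_\alpha Tx_i$ is order convergent to $Tx_i$.

We prove that part (3) implies part (1). Take a net $(S_\alpha)$ in $\mathcal A_G$ that converges strongly to $T$, and take $a\in\mathcal Z_G$ and $x\in E$. By \cite[Proposition~7.2]{DdJ}, an orthomorphism maps $\tau$-convergent nets to nets that converge in the unbounded topology generated by $\tau$. That topology is Hausdorff and weaker than $\tau$. Passing to the limit in $S_\alpha ax=aS_\alpha x$, we obtain $Tax=aTx$.

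We prove that part (1) implies part (2). Regard $E$ as an order dense ideal of its universal completion $L=C^\infty(K)$. The elements of $C(K)$ act on $E$ as orthomorphisms, and the components of $1$ act as its order projections. Each $g\in G$ extends to an order automorphism of $L$, and $g1$ is invertible in $L$. The map $\theta_g\colon u\mapsto(g1)^{-1}gu$ is a unital lattice automorphism of $L$, hence an algebra automorphism. Therefore $g(au)=\theta_g(a)gu$ for $a,u\in L$. In particular, an element of $C(K)$ that is fixed by all $\theta_g$ belongs to $\mathcal Z_G$.

Set $x\coloneqq(x_1,\dotsc,x_n)\in L^n$. For a finite set $\Phi\subseteq G$, let $M_\Phi$ be the $L$-submodule of $L^n$ that is generated by $\{\,hx:h\in\Phi\,\}$. Every element of $L$ is invertible on its support, so the Gram--Schmidt process can be carried out in $L^n$. It gives a unique symmetric idempotent matrix $Q_\Phi$ over $L$ with range $M_\Phi$. The entries of $Q_\Phi$ are in $C(K)$, and its trace $r_\Phi$ takes values in $\{0,\dotsc,n\}$.

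When $\Phi\subseteq\Psi$, the matrix $Q_\Psi-Q_\Phi$ is a symmetric idempotent, so its trace is the sum of the squares of its entries. Hence the $r_\Phi$ increase, and $Q_\Psi=Q_\Phi$ on the component where $r_\Psi=r_\Phi$. Let $e_\Phi$ be the component on which $r_\Phi$ equals $\sup_\Psi r_\Psi$. Then $e_\Phi\uparrow1$, and the $Q_\Phi$ converge entrywise in order to a matrix $Q$ over $C(K)$ with $e_\Phi Q=e_\Phi Q_\Phi$ for all $\Phi$.

Since $\theta_g(hx)=(g1)^{-1}ghx$, we have $\theta_g(M_\Phi)=M_{g\Phi}$. By uniqueness, $\theta_g(Q_\Phi)=Q_{g\Phi}$, and so $\theta_g(Q)=Q$. Thus the entries of $Q$ belong to $\mathcal Z_G$. Moreover, $Qx=x$, because $x\in M_\Phi$ as soon as $\Phi$ contains the identity. It now follows from part (1) that $Tx=TQx=QTx$, where $T$ acts coordinatewise. Hence
\[
e_\Phi Tx=e_\Phi Q_\Phi Tx=\sum_{h\in\Phi}a_h\,hx
\]
for suitable $a_h\in L$. For every component $e\leq e_\Phi$ on which all $a_h$ are bounded, the operator $S\coloneqq\sum_{h\in\Phi}(ea_h)h$ belongs to $\mathcal A_G$ and satisfies $Sx=eTx$.

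The components $e$ for which $eTx\in\mathcal A_Gx$ form an ideal of the Boolean algebra of all components. We have just seen that the supremum of this ideal is $1$. This gives the net in part (2).
\end{proof}

We conclude with the resulting versions of Schur's lemma and Burnside's theorem. By Theorem~\ref{thm:groups}, every Hausdorff topological group has a topologically faithful representation for which the three conditions hold.

\begin{corollary}
Let $E$, $\tau$, and $G$ be as in Theorem~\ref{thm:bicommutant}. The following are equivalent:
\begin{enumerate}
\item $G$ acts order indecomposably;
\item $\mathcal Z_G=\RR I$;
\item $\mathcal A_G$ is strongly dense in the space of all linear maps from $E$ into $E$.
\end{enumerate}
\end{corollary}

\begin{proof}
Only scalars commute with all linear maps, so parts (2) and (3) are equivalent by Theorem~\ref{thm:bicommutant}. The order projection onto an invariant band belongs to $\mathcal Z_G$, so part (2) implies part (1).

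Suppose that part (1) holds, and take $a\in\mathcal Z_G$ and $\lambda\in\RR$. Conjugation by an element of $G$ is a lattice automorphism of $\Orth(E)$, so $(a-\lambda I)^\pm\in\mathcal Z_G$. The kernels of these two orthomorphisms are invariant bands. Hence each of them is zero or injective. Their product is zero, so one of them is zero. Thus $a$ is comparable with $\lambda I$ for every $\lambda$, and the Archimedean property implies that $a$ is a scalar.
\end{proof}

\end{document}
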